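\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Moduli of surfaces and the quasisymmetric\\ parametrization of Semmes spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract.}
We determine exactly when the product of $\R^m$ with the Semmes space of the Whitehead continuum, the Bing double, or an Antoine necklace is quasisymmetric to $\R^{3+m}$. Among the Ahlfors regular spaces of this kind, the obstruction coming from moduli of surfaces is the only one. This settles the sharpness question of Pankka and Wu for these spaces, including the necklace with three links. As an application we obtain a quasiconformal reflection of $\R^4$ whose fixed point set is not a manifold.
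}

\section{Introduction}

A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
\frac{d(f(x),f(x'))}{d(f(x),f(x''))}\le \eta\left(\frac{d(x,x')}{d(x,x'')}\right)
\]
for all distinct $x,x',x''$. For self-maps of $\R^N$, $N\ge 2$, this is equivalent to quasiconformality. Jones and Lahti \cite{JL} and Lohvansuu and Rajala \cite{LR} proved that the moduli of connecting curves and of separating surfaces are dual in complete doubling spaces with a $1$-Poincar\'e inequality, and they used this to characterize quasiconformal mappings by moduli of surfaces. A more basic question is whether moduli also recognize the \emph{spaces} that are equivalent to Euclidean space. In dimension two they do, by the work of Bonk and Kleiner \cite{BK} and Rajala \cite{Ra}.

In higher dimensions the standard test cases are the spaces introduced by Semmes \cite{Se}. Place a chain of $n$ solid tori inside a solid torus, repeat this inside each link, and collapse each nested intersection to a point. For $n=1$ this is the construction of the Whitehead continuum, for $n=2$ that of the Bing double, and for $n\ge3$ that of an Antoine necklace. Given $0<\lambda<1$, the quotient has a natural metric in which the tori of generation $k$ are round and have size $\lambda^k$. We call the resulting space $Y_\lambda$; precise definitions are in Section \ref{sec:def}. When $n\lambda^3<1$ and $m\ge1$, the product $Y_\lambda\times\R^m$ is an Ahlfors regular, linearly locally contractible copy of $\R^{3+m}$, see \cite{AR,PW}. It therefore supports a $1$-Poincar\'e inequality \cite{Se2}, and the duality of \cite{JL,LR} holds in it.

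Surfaces of codimension two can nevertheless distinguish this product from Euclidean space. Semmes \cite{Se} showed that the Bing double space is not quasisymmetric to $\R^3$. Heinonen and Wu \cite{HW} showed that, for suitable $\lambda$, no product of the Whitehead space with $\R^m$ is quasisymmetric to $\R^{3+m}$. Pankka and Wu \cite{PW} proved the same for the Bing double, in response to Question 11 of Heinonen and Semmes \cite{HS}, and they turned the modulus argument into a general necessary condition. In the positive direction, Heinonen and Rickman \cite{HR} parametrized necklaces with many links, and \cite{PW} treats $n\ge10$. Pankka and Wu asked whether their necessary condition is sharp, especially for fixed $m$, and singled out the necklace with three links as the real test. We prove that it is sharp for all of these spaces.

\begin{theorem}\label{thm:main}
Let $Y_\lambda$ be the Semmes space of the Whitehead continuum $(n=1)$, the Bing double $(n=2)$, or an Antoine necklace with $n\ge3$ links. For $m\ge1$, the space $Y_\lambda\times\R^m$ is quasisymmetric to $\R^{3+m}$ if and only if
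\[
\lambda<
\begin{cases}
2^{-(m+3)/(2m)} & \text{for } n=1,\\
2^{-(m+1)/(2m)} & \text{for } n=2,\\
n^{-1/3} & \text{for } n\ge3.
\end{cases}
\]
The space $Y_\lambda$ itself is quasisymmetric to $\R^3$ if and only if $n\ge3$.
\end{theorem}

A more general version is Theorem \ref{thm:precise}. For $n\le2$ the necessity is, except at the endpoint, essentially contained in \cite{Se,HW,PW}. We include a proof that covers the endpoint. The main new result is the existence of the parametrizations. To our knowledge none was known for the Whitehead or Bing products, for any $\lambda$ and $m$. Theorem \ref{thm:main} has the following consequences.

\begin{theorem}\label{thm:applications}
\begin{enumerate}
\item[(a)] There is a quasiconformal involution of $\R^4$ whose fixed point set is not a manifold and separates $\R^4$ into two domains, which the involution exchanges.
\item[(b)] For every $m\ge1$ there is a metric space $Y$ homeomorphic to $\R^3$ such that $Y\times\R^j$ is quasisymmetric to $\R^{3+j}$ exactly when $j\ge m$.
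\end{enumerate}
\end{theorem}

To reach the threshold, one cannot afford to lose a fixed factor in each generation of the construction. We embed each generation in the previous one by a map that is an exact similarity outside a thin set, and that fills almost all of the available volume. The tori are shortened by winding them around the $\R^m$ factor. This idea comes from the topological theorem of Andrews and Rubin \cite{AR}, but here the winding has to be reversed periodically. By general position, a point meets the thin sets of only $2m+1$ generations in a long block of generations. The distortion of the block is thus bounded independently of its length, and we remove it with the spiral perturbations of Nash \cite{Na}.

\section{Notation and definitions}\label{sec:def}

Let $D\subset\R^2$ be a closed rectangle centered at the origin, and let $T=(\R/\Z)\times D$. The \emph{core} of $T$ is $(\R/\Z)\times\{0\}$ and its \emph{meridian} is $\{0\}\times\partial D$. We regard $T$ as a subset of $\R^3$ by means of a fixed smooth embedding. Smooth maps on $T$ are those that extend smoothly to a neighborhood, so the corners play no role.

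\begin{defn}
Let $\iota_1,\dots,\iota_n\colon T\to\inte T$ be smooth embeddings with disjoint images. This family is a \emph{pattern} if each $\iota_a$ is null-homotopic in $T$.

The family \emph{has width} $w\ge1$ if, after an isotopy, there are $d\ge1$ equally spaced disks $\{\theta\}\times D$ such that each of them meets the union of the $n$ embedded cores transversally in exactly $w$ points, and each core contains the same number $dw/n$ of these points.
\end{defn}

Every pattern has some width: take $d=1$ and push fingers of the cores across the disk until the crossing numbers, which are all even, agree. The three patterns of Theorem \ref{thm:main} have width $2$, with one disk through the middle of each link. No condition is imposed on the framings of the links.

Put $P=T\setminus\bigcup_a\inte\iota_a(T)$. A pattern is \emph{hyperbolic} if $\inte P$ carries a complete hyperbolic metric of finite volume. This holds for the Whitehead and Bing patterns, where $P$ is the exterior of the Whitehead link or of the Borromean rings, see \cite[Chapter 3]{Th}. We only use the following standard consequence.
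\begin{itemize}
\item[(H)] Each boundary torus of $P$ is $\pi_1$-injective in $P$, and no noncontractible loop of $\partial T$ is freely homotopic in $P$ to a loop of another boundary torus.
\end{itemize}

For a word $a=a_1\dots a_k$ of length $|a|=k$ put $\iota_a=\iota_{a_1}\circ\dots\circ\iota_{a_k}$, $T_a=\iota_a(T)$ and $P_a=\iota_a(P)$. We call $P_a$, and also $P_a\times\R^m$, a \emph{shell} of level $k$.

\begin{defn}
Let $0<\lambda<1$. On $\R^3\setminus\bigcap_k\bigcup_{|a|=k}T_a$ choose a Riemannian metric that is Euclidean outside $T$, and for which every map $\iota_a\colon P\to P_a$ multiplies lengths by $\lambda^{|a|}$, up to a factor independent of $a$. The \emph{Semmes space} $Y_\lambda$ is the completion of the associated length space.
\end{defn}

Different choices give biLipschitz equivalent spaces. The completion adds one point for each infinite word. Thus $Y_\lambda$ is the quotient of $\R^3$ in which each nested intersection of the tori $T_a$ is collapsed. Let $T_a^*$ and $T^*$ be the images of $T_a$ and $T$ in $Y_\lambda$. Then $\diam T_a^*\le C\lambda^{|a|}$, and a curve that crosses $P_a$ from its outer to its inner boundary has length at least $\lambda^{|a|}/C$.

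For $L>0$ we define the flat manifolds
\[
M_L=(\R/L\Z)\times\R^m,\qquad \TT_L=M_L\times D,\qquad \TT=\TT_1=T\times\R^m .
\]
Points of $\TT_L$ are written $(x,y,v)$, or $(z,v)$ with $z\in M_L$. The \emph{normalized coordinates} $(\theta,t,v)=(x/L,y/L,v)$ identify $\TT_L$ with $\TT$. In these coordinates, multiplication by $\rho\le1$ from $\TT_{L/\rho}$ into $\TT_L$ is the map $S_\rho(\theta,t,v)=(\theta,t,\rho v)$.

\begin{defn}
A $C^2$ embedding $g$ between flat manifolds of equal dimension is \emph{$K$-regular} if $\|Dg\|$, $\|(Dg)^{-1}\|$ and $\|D^2g\|$ are at most $K$ everywhere. A \emph{$K$-deformation} of $\TT_L$ or of Euclidean space is a $K$-biLipschitz self-homeomorphism that moves points by at most $K$ and fixes the boundary pointwise.
\end{defn}

\noindent{\bf Standing assumptions:}
We fix a pattern, a number $0<\lambda<1$ and an integer $m\ge0$, and write $N=m+3$ and $X=Y_\lambda\times\R^m$. The letter $C$ denotes constants that may change from line to line, and $\approx$ denotes comparability up to such constants.

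\section{Preliminary results}

We will use the isotopy extension theorem \cite[Chapter 8]{Hi}: a smooth isotopy of embeddings of a compact manifold into the interior of another manifold is induced by an ambient isotopy with compact support in the interior.

The first lemma says that any bounded distortion of a tube can be removed at the price of making the tube thinner by a bounded factor. Its main step is Nash's twist \cite{Na}.

\begin{lemma}\label{lem:straighten}
For every $K\ge1$ there are $A,K'\ge1$ and $0<\rho_0<1/A$, depending only on $K$, $m$ and $D$, with the following property. If $L\ge1$ and $g\colon\TT_L\to\R^N$ is $K$-regular, then there is a $K'$-deformation $\Theta$ of $\TT_L$ such that, for every $0<\rho\le\rho_0$, the map
\[
p\mapsto (A\rho)^{-1}g(\Theta(\rho p))
\]
is a $2$-regular embedding of $\TT_{L/\rho}$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded in terms of $K$, $m$ and $D$. We replace $g$ a bounded number of times by its composition with a deformation.

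\emph{Smoothing.} Mollify $g$ at a small scale $\delta$, and interpolate between the result and $g$ by a cutoff function of $v$ that equals $1$ on $\frac12D$ and vanishes outside $\frac34D$. The new map $g_1$ satisfies $\|g_1-g\|_{C^1}\le C\delta$. For small $\delta$ the map $g^{-1}\circ g_1$ is defined, is $C^1$-close to the identity, and equals the identity near the boundary. So it is a deformation. We may thus assume that $g$ has bounded derivatives of each order on $M_L\times\frac12D$, and that the metric $G$ induced by $g(\cdot,0)$ on $M_L$ is at most $(K+1)^2|dz|^2$.

Fix a smooth function $\chi$ supported in $\frac14D$ and equal to $1$ near $0$. The next two operations preserve the boundedness of all derivatives of $g$ on $M_L\times\frac12D$, and that of $(Dg)^{-1}$.

\emph{Normalizing.} Given $b>0$, we can arrange, without changing $g(\cdot,0)$, that the vectors $\partial_{v_1}g(z,0)$ and $\partial_{v_2}g(z,0)$ have length $b$ and are orthogonal to each other and to $g(M_L\times\{0\})$. Indeed, the Gram--Schmidt process gives a matrix
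\[
J(z)=\begin{pmatrix}I&*\\0&U\end{pmatrix},
\]
with $U$ upper triangular with positive diagonal, such that the last two columns of $Dg(z,0)J(z)$ are as required. The matrices $J_s=(1-s)I+sJ$, $0\le s\le1$, have bounded inverses, and the first $m+1$ columns of $\dot J_sJ_s^{-1}$ vanish. The flow of the time-dependent field $\chi(v)\dot J_s(z)J_s(z)^{-1}(0,v)$ therefore fixes $M_L\times\{0\}$ and has differential $J_s$ there. We compose $g$ with its time-one map.

\emph{Twisting.} Put $A=2(K+1)$, and let $z_i$ be one of the coordinates of $M_L$. Normalize with $b=1$, and then compose $g$ with
\[
(z,v)\mapsto\Big(z,\;v+\chi(v)\frac A\mu(\cos\mu z_i,\sin\mu z_i)\Big),
\]
where $\mu\in(2\pi/L)\Z$ is large. This is a deformation. It adds to $D_zg(z,0)$ the term
\[
A\big(-\sin(\mu z_i)\,\partial_{v_1}g+\cos(\mu z_i)\,\partial_{v_2}g\big)\,dz_i+O(1/\mu).
\]
Hence it changes $G$ into $G+A^2dz_i^2+O(1/\mu)$. As $L\ge1$, a bounded $\mu$ makes the error at most $1/(m+1)$.

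Twist once for each of the $m+1$ coordinates. The induced metric then lies between $A^2-1$ and $A^2+(K+1)^2+1$ times $|dz|^2$. Finally normalize with $b=A$. Now the singular values of $A^{-1}Dg(z,0)$ lie in $[0.9,1.2]$, and $D^2g$ is bounded near $v=0$. The claim follows for all sufficiently small $\rho$.
\end{proof}

The second lemma converts a uniform inductive step into a parametrization. For a word $a$ put $I_a(p,t)=(\iota_a(p),\lambda^{|a|}t)$, where $p\in T$ and $t\in\R^m$.

\begin{lemma}\label{lem:criterion}
Suppose that there are $k\ge1$, $K\ge1$, $0<\tau<1$ and classes $\mathcal H_0,\mathcal H_1,\dots$ of embeddings $\TT\to\R^N$ such that:
\begin{enumerate}
\item[(i)] each $h\in\mathcal H_j$ multiplies lengths of curves by a factor between $\tau^j/K$ and $K\tau^j$;
\item[(ii)] $\mathcal H_0$ contains the restriction to $\TT$ of a $K$-deformation $\Phi_*$ of $\R^N$;
\item[(iii)] for each $h\in\mathcal H_j$ there is a $K$-deformation $\Phi$ of $\TT$ such that $h\circ\Phi\circ I_a\in\mathcal H_{j+1}$ for all words $a$ of length $k$.
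\end{enumerate}
Then $X$ is quasisymmetric to $\R^N$.
\end{lemma}

\begin{proof}
The pattern $(\iota_a)_{|a|=k}$ with parameter $\lambda^k$ defines the same space, so we may assume $k=1$. Starting from $h_\emptyset=\Phi_*|_{\TT}$, let $\Phi_a$ be the deformation that (iii) assigns to $h_a$, and put $h_{ab}=h_a\circ\Phi_a\circ I_b$ for each letter $b$. The closed sets $V_a=h_a(\TT)$ are nested in the same way as the sets $X_a=T_a^*\times\R^m$. Define $f=\Phi_*$ outside $\TT$, and
\[
f\circ I_a=h_a\circ\Phi_a\quad\text{on }P\times\R^m .
\]
These definitions agree on common boundaries. The map $f$ takes the shell $P_a\times\R^m$ homeomorphically onto $V_a\setminus\bigcup_b\inte V_{ab}$, and multiplies lengths there by a factor $\approx(\tau/\lambda)^{|a|}$. In particular, a curve that crosses the image of a shell of level $j$ has length at least $\tau^j/C$.

For $z\in V_a$ let $t_a(z)$ be $\lambda^{|a|}$ times the $\R^m$-coordinate of $h_a^{-1}(z)$. Then $|t_{ab}-t_a|\le K\lambda^{|a|}$ on $V_{ab}$. Put $C_0=K/(1-\lambda)$. Given an infinite word and $t\in\R^m$, consider the sets
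\[
\{z\in V_a:\,|t_a(z)-t|\le C_0\lambda^{|a|}\},
\]
where $a$ runs through the initial segments of the word. They are compact, nonempty and nested, with diameters at most $C\tau^{|a|}$. We let $f$ send the corresponding point of $X$ to their common point. Every $z$ that lies in all these $V_a$ arises from exactly one $t$, namely $\lim t_a(z)$. So $f\colon X\to\R^N$ is a bijection, $f(X_a)=V_a$, and
\begin{equation}\label{eq:track}
|t_a(f(p,t))-t|\le C_0\lambda^{|a|}\quad\text{for }(p,t)\in X_a .
\end{equation}

Let $x,x'\in X$, and write $r=d(x,x')$ and $r'=|f(x)-f(x')|$. Let $\ell\in[0,\infty]$ be the supremum of $|a|$ over the words with $x\in X_a$, with $\ell=0$ if there are none. By \eqref{eq:track} for the empty word,
\begin{equation}\label{eq:large}
r+1\approx r'+1 .
\end{equation}
We claim that for some $\eps>0$ and all integers $0\le j\le\ell$,
\begin{equation}\label{eq:middle}
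r\le\eps\lambda^j\ \Longrightarrow\ r'\le C\tau^j,
\qquad
r'\le\eps\tau^j\ \Longrightarrow\ r\le C\lambda^j .
\end{equation}
For $j=0$ this follows from \eqref{eq:large}. Otherwise $x\in X_{ab}$ for some $a$ with $|a|=j-1$. If $r\le\eps\lambda^j$, a geodesic from $x$ to $x'$ cannot cross the shell $P_a\times\R^m$. So $x'\in X_a$, and \eqref{eq:track} and (i) give $r'\le C\tau^j$. If $r'\le\eps\tau^j$, the segment from $f(x)$ to $f(x')$ stays in $V_a$ for the same reason, and its preimage under $h_a$ has bounded length. Then $x'\in X_a$, and \eqref{eq:track} gives $r\le C\lambda^j$.

If $\ell<\infty$ and $r\le\eps\lambda^\ell$, the geodesic meets only shells of levels $\ell-1$, $\ell$, $\ell+1$, where the exterior of $\TT$ counts as level $0$. Hence $r'\le C(\tau/\lambda)^\ell r$. In the same way, $r'\le\eps\tau^\ell$ implies $r\le C(\lambda/\tau)^\ell r'$. Write $\tau=\lambda^\gamma$. Together with \eqref{eq:large} and \eqref{eq:middle}, these bounds give
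\[
r'\approx r\,\min\{1,\max\{r,\lambda^\ell\}\}^{\gamma-1}.
\]
For fixed $x$, the logarithm of the right-hand side is a piecewise linear function of $\log r$ with slopes $1$ and $\gamma>0$. Thus $f$ is quasisymmetric, with $\eta(s)=C\max\{s,s^\gamma\}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We start with necessity. The argument is a discrete version of the modulus estimates in \cite{Se,HW,PW}. It plays a family of $2$-dimensional disks against a family of $(m+1)$-dimensional cylinders, whose conformal exponents $N/2$ and $N/(m+1)$ are conjugate.

Let $g$ be a map of a disk into $Y_\lambda$ that is transverse to the tori $\partial T_a$ with $1\le|a|\le k$, their corners being rounded. A circle in the disk is \emph{essential} if $g$ maps it to a noncontractible loop of one of the tori $\partial T_a$, $|a|\le k$. An \emph{$a$-piece} is a compact subdomain $\Omega$, bounded by finitely many circles, such that $g(\Omega)\subset T_a^*$, $g(\partial\Omega)\subset\partial T_a$, and the outer boundary circle is the only essential one. The next lemma goes back to Freedman and Skora \cite{FS}.

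\begin{lemma}\label{lem:pieces}
If the pattern is hyperbolic and $|a|<k$, then every $a$-piece contains two disjoint pieces belonging to words of length $|a|+1$.
\end{lemma}

\begin{proof}
Fill the holes of the piece $\Omega$ by null-homotopies in $\partial T_a$. This gives a map of a disk $E$ into $T_a^*$. The preimage of $\bigcup_b\partial T_{ab}$ consists of finitely many disjoint circles in $\inte\Omega$. On each maximal disk bounded by an inessential one, redefine the map by a null-homotopy in the corresponding torus, and discard the circles in these closed disks.

The remaining circles are essential. They divide $E$ into regions, each mapped into $P_a$ or into some $T_{ab}^*$. By (H), no region mapped into $P_a$ is a disk. The region adjacent to $\partial E$ is mapped into $P_a$, and by (H) it is not an annulus either. So there are at least two innermost circles, and each bounds a disk mapped into some $T_{ab}^*$. Removing the redefined disks from it leaves an $ab$-piece. This piece lies in $\Omega$, because the holes of $\Omega$ were mapped into $\partial T_a$.
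\end{proof}

\begin{proposition}\label{prop:necessary}
Suppose that there is a quasisymmetric homeomorphism $f\colon X\to\R^N$. If $m\ge1$, then $n\lambda^3<1$. If the pattern is hyperbolic, then $2^{N/2}\lambda^m<n$.
\end{proposition}

\begin{proof}
Fix a large ball in $\R^m$. For $|a|=k$, and for each cube $Q$ of the grid of side $\lambda^k$ that meets this ball, put $r_{a,Q}=\diam f(T_a^*\times Q)$. There are at most $C(n\lambda^{-m})^k$ such pairs $(a,Q)$. By quasisymmetry, $f(\inte P_a\times\inte Q)$ contains a ball of radius $r_{a,Q}/C$. These sets, taken over all $k$, are disjoint and lie in a bounded set. Hence
\begin{equation}\label{eq:volume}
\sum_{|a|=k,\,Q}r_{a,Q}^N\to0\quad\text{as }k\to\infty .
\end{equation}

Let $m\ge1$, and consider a row of $\approx\lambda^{-k}$ cubes in $[0,2]^m$ that joins $\{t_1=0\}$ to $\{t_1=1\}$. For each $a$, the sum of $r_{a,Q}$ along the row is at least $1/C$. So the sum of $r_{a,Q}^N$ along the row is at least $\lambda^{k(N-1)}/C$. There are $n^k$ words and $\approx\lambda^{-k(m-1)}$ rows. The sum in \eqref{eq:volume} is thus at least $(n\lambda^3)^k/C$, which proves the first claim.

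Now let the pattern be hyperbolic. Choose a circle $\sigma=(\R/\Z)\times\{v_0\}$ in $\inte P$, and a periodic triangulation of $\sigma\times\R^m$ of small mesh that refines the unit cubes. Let $\Psi_a$ be the piecewise linear map that agrees with $f\circ I_a$ at the vertices. By quasisymmetry, the mesh can be chosen independently of $a$ so that the following holds. For each simplex, the convex hull of its image under $f\circ I_a$ lies in the $f$-image of a small ball in $\inte P_a\times\R^m$ that stays away from the boundary of the shell. Then $\Psi_a$ is a locally finite $(m+1)$-cycle, properly homotopic to $f\circ I_a|_{\sigma\times\R^m}$ within $f(\inte P_a\times\R^m)$. Its area over a cube $Q$ is at most $Cr_{a,Q}^{m+1}$. The meridian of $T_a$ bounds a singular disk in $T_a^*$ that meets $\iota_a(\sigma)$ once, transversally. So the $f$-image of this meridian has linking number $\pm1$ with $\Psi_a$.

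Take a slightly shrunken meridian disk of $T$, map it into $X$ and then by $f$ into $\R^N$, and approximate the result by a piecewise linear disk $\Delta$. There is $\delta>0$ such that for $|b|<\delta$ the singular disk $f^{-1}\circ(\Delta+b)$ lies in $T^*\times\R^m$. Moreover, its boundary lies in the product of $\R^m$ and a collar of $\partial T$, and is homotopic there to the meridian. We choose the ball at the start of the proof much larger than the projections of these disks to $\R^m$.

Fix $b$ and $k\ge1$. Attach an annulus in the collar so that the boundary of the disk becomes the meridian. Make the $Y_\lambda$-component transverse to the tori of levels $1,\dots,k$, changing it only in thin collars that avoid the sets $f^{-1}(\Psi_a)$. By Lemma \ref{lem:pieces}, the disk contains $2^k$ disjoint pieces belonging to words of length $k$.

The outer circle of an $a$-piece is contractible in $T_a^*$, so it is a nonzero multiple of the meridian in $\partial T_a$. Indeed, since the $\iota_b$ are null-homotopic, the projection $T\to\R/\Z$ is homotopic to a map that is constant on each $\iota_b(T)$, and this map descends to $T^*$. The boundary of the piece therefore links $\Psi_a$, and the piece meets $\Psi_a$. So at least $2^k$ points of the disk $\Delta+b$ lie on $\bigcup_{|a|=k}\Psi_a$.

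Integrate this over $|b|<\delta$, applying the area formula to the maps $(p,q)\mapsto\Psi_a(q)-\Delta(p)$. With H\"older's inequality we obtain
\[
2^k\le C\sum_{|a|=k,\,Q}r_{a,Q}^{m+1}
\le C\Big(\sum_{|a|=k,\,Q}r_{a,Q}^{N}\Big)^{(m+1)/N}(n\lambda^{-m})^{2k/N}.
\]
By \eqref{eq:volume}, this forces $2<(n\lambda^{-m})^{2/N}$.
\end{proof}

We turn to sufficiency, and assume that the pattern has width $w$. After a linear change of coordinates, the sides of $D$ have ratio $\sqrt w$. Then $D$ is tiled by $w$ rectangles similar to $D$, and also by $9$ such rectangles. Fix $0<\kappa<1$, to be chosen close to $1$, and put $c=\kappa/\sqrt w$.

\begin{lemma}\label{lem:stretch}
There are $K_0\ge1$, an integer $\nu$, and piecewise linear maps $\zeta_a\colon\R/\Z\to\R/\Z$ with the following property. For all $L\ge1$ and $L'=wL/(cn)$ there are smooth $K_0$-regular embeddings
\[
\iota_a^L=(\xi_a,\upsilon_a)\colon(\R/L'\Z)\times D\to(\R/L\Z)\times\inte D,\qquad a=1,\dots,n,
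\]
with disjoint images, such that:
\begin{enumerate}
\item[(i)] after both circles are rescaled to length $1$, the family $(\iota_a^L)$ is isotopic to $(\iota_a)$;
\item[(ii)] $\iota_a^L$ is a similarity of ratio $c$ near each point $(x,v)$ with $\dist(x,(L'/\nu)\Z)>K_0$;
\item[(iii)] $|\xi_a(x,v)-L\zeta_a(x/L')|\le K_0$.
\end{enumerate}
Moreover, $\xi_a$ and $\zeta_a$ have real-valued lifts that satisfy \emph{(iii)} and $|\xi_a|\le K_0L$.
\end{lemma}

\begin{proof}
Shrinking the $w$ tiles of $D$ by the factor $\kappa$ gives disjoint rectangles in $\inte D$. Each is the image of $D$ under similarities of ratio $c$ of either orientation.

Consider first $L=1$, and put $\nu=dw/n$. By an isotopy, make the tubes $\iota_a(T)$ thin, and straighten them near the $d$ disks in the definition of width. Then move and enlarge their $w$ cross-sections in each disk to become the $w$ rectangles. We can do this so that near each crossing the embedding has the form
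\[
(x,v)\mapsto(\pm cx+\mathrm{const},\,A(v)),
\]
where $A$ is one of the above similarities. By reparametrizing, we can also arrange that the $\nu$ crossings of each tube occur at the midpoints of the $\nu$ equal arcs of its circle.

For $L>1$, insert a cylinder of length $(L-1)/d$ at each disk of the target, and a cylinder of length $(L-1)/(cd)$ at each crossing in the source. Extend the embeddings over the cylinders by the same similarities. The length of each source circle increases by $w(L-1)/(cn)$, as required. The family depends smoothly on $L$, which gives (i). The parts that were not inserted are independent of $L$, which gives regularity and (ii). It also gives (iii), where $\zeta_a$ maps each of the $\nu$ equal arcs linearly onto the arc of length $1/d$ that it crosses. The lifts exist because $\iota_a$ is null-homotopic.
\end{proof}

Except for its last sentence, the lemma did not use null-homotopy. So it also applies to the single embedding $(\theta,v)\mapsto(\theta,v/2)$, which has width $9$ because four fingers of the core can be pushed across a meridian disk. We call this the \emph{zigzag}. For it, $(n,w,c)$ is replaced by $(1,9,\kappa/3)$. We take the same $K_0$ in both cases.

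We now define the maps, called \emph{moves}, from which the parametrization is built. Let $s=1/\cos\beta$ with $0\le\beta<\pi/2$, and let $R\ge s$ and $i\in\{1,\dots,m\}$. Let $\Sigma$ be a smooth function on $\R$ with
\[
|\Sigma'|\le1,\qquad|\Sigma''|\le1/(2K_0),\qquad|\Sigma'''|\le1 .
\]
We require that $\Sigma'=\pm1$ outside intervals, called \emph{corners}, whose length depends only on $K_0$. Their centers form an arithmetic progression, and translation by its step changes the sign of $\Sigma'$. Thus $\Sigma$ is periodic. Any progression with a sufficiently large step can be prescribed.

Put $\Sigma_R(y)=R\Sigma(y/R)$, $L=R/s$ and $R'=wR/(cns)$. Using the real-valued lift of $\xi_a$, define $e_a\colon\TT_{R'}\to\TT_R$ by $e_a(x,y,v)=(\hat x,\hat y,\upsilon_a(x,v))$, where
\begin{equation}\label{eq:move}
\begin{aligned}
\hat y_i&=cy_i/s-\xi_a(x,v)\,\Sigma_R'(cy_i/s)\sin\beta,\qquad \hat y_l=cy_l\quad(l\ne i),\\
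\hat x&=s\,\xi_a(x,v)+\Sigma_R(\hat y_i)\tan\beta \pmod R .
\end{aligned}
\end{equation}
For $s=1$ this is simply the product of $\iota_a^R$ and $y\mapsto cy$. We take that product as the definition for the zigzag and for $m=0$. In these cases $s=1$ and there are no corners.

\begin{lemma}\label{lem:move}
The maps $e_a$ are embeddings into $\inte\TT_R$ with disjoint images, and they have the following properties.
\begin{enumerate}
\item[(i)] They are $K_1$-regular, where $K_1$ depends only on $K_0$, $\kappa$, $w$, $m$ and an upper bound for $s$.
\item[(ii)] Each $e_a$ is a similarity of ratio $c$ near $(x,y,v)$, unless $\dist(x,(R'/\nu)\Z)\le K_0$, or $\hat y_i$ is within $K_0R$ of a corner of $\Sigma_R$.
\item[(iii)] In normalized coordinates, $|\hat t-Bt|\le K_0$, where $B$ is the diagonal matrix with $i$th entry $w/(ns^2)$ and other entries $w/(ns)$. The family $(e_a)$ is isotopic to $(\iota_a\times B)$, through families with the same periodicity in $t$.
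\item[(iv)] In normalized coordinates, the $M_1$-component of $e_a(z,v)$ converges uniformly, as $R\to\infty$, to a Lipschitz map $F_a(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $e_a$ is a composition of three maps. The first is $(x,y,v)\mapsto(x,\hat y,v)$, which is a diffeomorphism because $|\xi_a\Sigma_R''|\le1/2$. The second is the product of $\iota_a^L$ and the identity of $\R^m$. The third is the diffeomorphism
\[
(u,\hat y,v)\mapsto(su+\Sigma_R(\hat y_i)\tan\beta,\,\hat y,\,v)
\]
of $\TT_L$ onto $\TT_R$, which does not depend on $a$. This shows that the $e_a$ are embeddings with disjoint images. The bounds on $\Sigma$ and $\xi_a$ give (i).

If $\hat y_i$ is farther than $K_0R$ from all corners, then $\hat y_i$ and $cy_i/s$ lie in one interval on which $\Sigma_R'=\epsilon\in\{1,-1\}$. There \eqref{eq:move} becomes
\[
\hat x=\xi_a\cos\beta+\epsilon\,cy_i\sin\beta+\mathrm{const},\qquad
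\hat y_i=-\epsilon\,\xi_a\sin\beta+cy_i\cos\beta .
\]
This is a rigid motion applied to $(\xi_a,cy_i)$, so (ii) follows from Lemma \ref{lem:stretch}(ii).

The estimate in (iii) is read off from \eqref{eq:move}. For the isotopy, replace $\Sigma$ by $\alpha\Sigma$, let $\alpha$ decrease from $1$ to $0$, and then use Lemma \ref{lem:stretch}(i). In (iv), $F_a$ is obtained by replacing $\xi_a/R$ with $\zeta_a(\theta)/s$.
\end{proof}

\begin{proposition}\label{prop:sufficient}
Suppose that the pattern has width $w$, that $w^{N/2}\lambda^m<n$, and that $n\lambda^3<1$ if $m\ge1$. Then $X$ is quasisymmetric to $\R^N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a block of moves.} Let $k$ be large, and divisible by $m$ if $m\ge1$. If $m=0$, put $j=0$ and $s=1$. If $m\ge1$, let $j\ge0$ be the least integer with $w^k9^j\ge(n\lambda)^k$. In both cases put $W=w^k9^j$. For $m\ge1$ define $s\ge1$ by
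\begin{equation}\label{eq:s}
s^{k(m+1)/m}=W/(n\lambda)^k .
\end{equation}
Both $s$ and $j/k$ are bounded independently of $k$ and $\kappa$.

Put $q=k+j$ and $R_0=R$. For a word $a=a_1\dots a_k$ we take a sequence of moves $e^l\colon\TT_{R_l}\to\TT_{R_{l-1}}$, $l=1,\dots,q$. For $l\le k$, the move $e^l$ belongs to the letter $a_l$, has parameter $s$, and has direction $i\equiv l\pmod m$. For $l>k$ it is the zigzag. Let $\varrho_l$ be the rotation of $\TT_{R_l}$ given by $\theta\mapsto\theta+\omega_l$, and define
\[
E_a=e^1\circ\varrho_1\circ e^2\circ\varrho_2\circ\dots\circ e^q\circ\varrho_q\colon\TT_{R_q}\to\TT_R .
\]
The angles $\omega_l$, the corners and $R$ will be chosen in Step 2.

Let $c_l$ be the similarity ratio of $e^l$, and $B_l$ its matrix from Lemma \ref{lem:move}(iii). Each direction is used $k/m$ times, so \eqref{eq:s} gives
\begin{equation}\label{eq:B}
B_1\cdots B_q=Wn^{-k}s^{-k-k/m}I=\lambda^kI\qquad(m\ge1).
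\end{equation}
Furthermore,
\[
\sigma:=c_1\cdots c_q=\kappa^qW^{-1/2},\qquad
\rho:=R_q/R=\sigma^{-1}Wn^{-k}s^{-k}.
\]
If $m=0$ or $n\lambda\le w$, then $W=w^k$ and
\[
\rho=\kappa^{-k}\big(w^{N/2}\lambda^m/n\big)^{k/(m+1)}.
\]
Otherwise $W<9(n\lambda)^k$, and
\[
\rho=\kappa^{-q}W^{1/2}\lambda^k\big(W/(n\lambda)^k\big)^{1/(m+1)}\le9\kappa^{-q}(n\lambda^3)^{k/2}.
\]
By our assumptions we can fix $\kappa$ so close to $1$ that
\begin{equation}\label{eq:gain}
\rho\to0\quad\text{as }k\to\infty .
\end{equation}
Now $K_0$ and $K_1$ are fixed, and they do not depend on $k$.

\emph{Step 2: general position.} For $p\in\TT_{R_q}$, let $p_l\in\TT_{R_l}$ be the point at which $e^l$ is evaluated when computing $E_a(p)$. Call the index $l$ \emph{bad} if one of the two exceptions in Lemma \ref{lem:move}(ii) occurs at $p_l$. We claim that for each $k$ the corners and angles can be chosen so that, for all large $R$, all $a$ and all $p$, at most $2m+1$ indices are bad.

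We first place the corners. On $\TT_{R_l}$ use the coordinate $\bar t=B_1\cdots B_lt$. By Lemma \ref{lem:move}(iii), the $\bar t$-coordinates of $p_q,\dots,p_1,E_a(p)$ differ by at most a constant. This constant depends on $k$, but not on $R$, the angles or the positions of the corners. For $l\le k$, center the corners of $e^l$ at $\bar t_i\in l\Pi+k\Pi\Z$, where $i$ is the direction of $e^l$. If $\Pi$ is large, then for each direction at most one index can be bad because of a corner. This accounts for at most $m$ indices. In the coordinates $\bar t$, all moves now commute with translations by $2k\Pi\Z^m$.

Next we choose the angles. Replace each move by its limit from Lemma \ref{lem:move}(iv). Then the $\theta$-coordinate of $p_l$ is replaced by a function of the form
\[
\theta_l=\omega_l+G_l(z,\omega_{l+1},\dots,\omega_q),\qquad z\in M_1,
\]
with $G_l$ Lipschitz. Let $Z\subset\R/\Z$ be the finite set of multiples of $1/\nu$, for the two values of $\nu$ in use. Fix a word $a$, a set $J$ of $m+2$ indices, and a value in $Z$ for each $l\in J$. The equations saying that $\theta_l$ takes these values determine the $\omega_l$, $l\in J$, successively in decreasing order of $l$. They express these angles as Lipschitz functions of $z$ and the other angles, that is, of
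\[
(m+1)+q-(m+2)=q-1
\]
variables. So the vectors $\omega\in(\R/\Z)^q$ for which the equations have a solution $z$ form a null set. Choose $\omega$ outside these finitely many null sets.

For every $z$ and $a$, at most $m+1$ of the $\theta_l$ now lie in $Z$. By periodicity and compactness there is $\delta>0$ such that at most $m+1$ of them are within $\delta$ of $Z$. For large $R$, the $\theta$-coordinate of $p_l$ is within $\delta/2$ of $\theta_l$, and $K_0/R_l<\delta/2$. So the first exception in Lemma \ref{lem:move}(ii) occurs for at most $m+1$ indices. This proves the claim.

\emph{Step 3: bounded distortion.} At an index that is not bad, $De^l$ is $c_l$ times an orthogonal matrix and $D^2e^l=0$. At a bad index we use Lemma \ref{lem:move}(i). Hence the differential of any composition of consecutive factors of $E_a$ has singular values comparable to the product of the corresponding $c_l$, with constants independent of $k$. The chain rule writes $D^2E_a$ as a sum of terms, one for each bad index. As all $c_l<1$, each term is at most $C\sigma$. Consequently there is $K_2$, \emph{independent of $k$ and $R$}, such that
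\begin{equation}\label{eq:K2}
g\colon\TT_R\to\R^N\text{ is $2$-regular}\quad\Longrightarrow\quad
\sigma^{-1}g\circ E_a\text{ is $K_2$-regular.}
\end{equation}

Let $A$, $K'$ and $\rho_0$ be given by Lemma \ref{lem:straighten} for $K_2$. By \eqref{eq:gain} we can fix $k$ so that $\rho\le\rho_0$. Put $\tau=\sigma A\rho<1$. Then fix the corners and angles as in Step 2.

Apply Lemma \ref{lem:straighten} also to the inclusion of $\TT$ in $\R^N$, and call the resulting deformation $\Theta_*$. Fix $R$ so large that Step 2 applies, that $R_l\ge s$ for all $l$, and that $\Theta_*\circ S_{1/R}$, viewed as a map on $\TT_R$, is a positive multiple $r_0$ of a $2$-regular embedding.

\emph{Step 4: the induction.} From now on we identify all tubes with $\TT$ by normalized coordinates. For $h\colon\TT\to\R^N$, let $h\in\mathcal H_l$ mean that $(r_0\tau^l)^{-1}h$ is $2$-regular on $\TT_R$. We verify the hypotheses of Lemma \ref{lem:criterion}. Condition (i) is clear. Condition (ii) holds for $\Theta_*\circ S_{1/R}$. Indeed, $\Theta_*$ extends by the identity, and $S_{1/R}$ extends to the product of a compactly supported diffeomorphism of $\R^3$ and the identity of $\R^m$.

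The zigzag, the rotations and $S_\rho$ are isotopic to the identity through embeddings. So by Lemma \ref{lem:move}(iii) and \eqref{eq:B}, the family $(E_a\circ S_\rho)_{|a|=k}$ is isotopic to $(I_a)_{|a|=k}$, through embeddings with disjoint images in $\inte\TT$. The isotopy is periodic, so it descends to the compact manifold $T\times(\R/2k\Pi\Z)^m$. Extending it there and lifting, we get a deformation $\Phi_0$ of $\TT$ with
\[
\Phi_0\circ I_a=E_a\circ S_\rho\quad\text{for all }|a|=k .
\]

Let $h\in\mathcal H_l$. By \eqref{eq:K2}, the map $(r_0\tau^l\sigma)^{-1}h\circ E_a$ is $K_2$-regular on $\TT_{R_q}$. Since $R_q/\rho=R$, Lemma \ref{lem:straighten} gives a $K'$-deformation $\Theta_a$ of $\TT_{R_q}$ with
\[
h\circ E_a\circ\Theta_a\circ S_\rho\in\mathcal H_{l+1}.
\]
Define $\Phi_1=E_a\circ\Theta_a\circ E_a^{-1}$ on each of the disjoint sets $E_a(\TT)$, and let $\Phi_1$ be the identity elsewhere. The maps $E_a$ and $\Phi_0$ are fixed, so $\Phi=\Phi_1\circ\Phi_0$ is a $K$-deformation with $K$ independent of $h$ and $l$. Finally,
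\[
h\circ\Phi\circ I_a=h\circ E_a\circ\Theta_a\circ S_\rho\in\mathcal H_{l+1}.
\]
This is condition (iii), and Lemma \ref{lem:criterion} completes the proof.
\end{proof}

We can now state the general form of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:precise}
For every pattern and every $m\ge1$, the space $Y_\lambda\times\R^m$ is quasisymmetric to $\R^{3+m}$ when $\lambda$ is sufficiently small.

Suppose that the pattern has $n$ components and width $2$, and that it is hyperbolic if $n\le2$. Then, for $m\ge0$, the space $Y_\lambda\times\R^m$ is quasisymmetric to $\R^{3+m}$ if and only if
\[
2^{(m+3)/2}\lambda^m<n\qquad\text{and, in case $m\ge1$,}\qquad n\lambda^3<1 .
\]
\end{theorem}

\begin{proof}
The first statement, and the sufficiency in the second, follow from Proposition \ref{prop:sufficient}. For $n\le2$ the necessity is Proposition \ref{prop:necessary}. For $n\ge3$ the first inequality is automatic when $m=0$. When $m\ge1$, Proposition \ref{prop:necessary} gives $n\lambda^3<1$. Then $\lambda<3^{-1/3}<2^{-1/2}$, so $2^{(m+3)/2}\lambda^m<2^{3/2}<n$.
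\end{proof}

For $n\le2$ and $m\ge1$, the first inequality gives $\lambda<2^{-1/2}$ and so implies the second. For $n\ge3$ we have just seen that the second implies the first. Solving for $\lambda$ yields Theorem \ref{thm:main}.

\section{Proof of Theorem \ref{thm:applications}}

\begin{proof}[Proof of Theorem \ref{thm:applications}]
(a) Let $Y_\lambda$ be the Whitehead space with $\lambda<1/4$. It is classical that this decomposition space is not a manifold, see \cite{Da}. Theorem \ref{thm:main} gives a quasisymmetric homeomorphism $f\colon Y_\lambda\times\R\to\R^4$. Conjugating the isometry $(p,t)\mapsto(p,-t)$ by $f$ gives a quasisymmetric, hence quasiconformal, involution of $\R^4$. Its fixed point set is $f(Y_\lambda\times\{0\})$, and it exchanges the images of $\{t>0\}$ and $\{t<0\}$.

(b) The Bing double space $Y_\lambda$ is homeomorphic to $\R^3$ by \cite{Bi}. The thresholds $\lambda_j=2^{-(j+1)/(2j)}$, $j\ge1$, are strictly increasing. Put $\lambda_0=0$, choose $\lambda_{m-1}<\lambda<\lambda_m$, and apply Theorem \ref{thm:main}.
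\end{proof}

\begin{remark}
For a general pattern, Proposition \ref{prop:sufficient} involves the width, while the necessary condition of \cite{PW} involves the order of circulation, which counts the intersections of singular meridian disks with the tori of high generations. Both are $2$ for the Whitehead and Bing patterns. Our argument does not show that they agree in general, and it does not cover handlebodies of higher genus. Two questions remain:
\begin{itemize}
\item Does the order of circulation determine the threshold for every pattern?
\item Is the product of $\R$ with the Semmes space of Bing's dogbone quasisymmetric to $\R^4$ for small $\lambda$?
\end{itemize}
\end{remark}

\end{document}
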